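\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newcommand{\p}{\partial}
\newcommand{\mm}{\mathfrak m}
\newcommand{\nn}{\mathfrak n}
\newcommand{\ee}{\mathbf e}
\newcommand{\bn}{\mathbf n}
\newcommand{\dxi}{\frac{d\xi}{|\xi|}}
\newcommand{\ul}{\underline{\lambda}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\sgn}{\operatorname{sgn}}
\numberwithin{equation}{section}

\begin{document}
\title[Blow-up for supercritical 2D Boussinesq equations]
{Finite time blow-up for the 2D Boussinesq equations with logarithmically supercritical velocities or dissipation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The 2D Boussinesq-Navier-Stokes equations with critical dissipation are globally regular. We prove that regularity is lost when the velocity is made more singular, or the dissipation weaker, by a sufficiently large power of a logarithm. In the whole plane and without a force, a compactly supported H\"older continuous temperature develops a jump discontinuity in finite time. In particular, the global regularity theorem of Chae and Wu for logarithmically supercritical velocities is false for large powers. The singularity is produced by an infinite sequence of rarefaction waves on a slightly inclined, unstably stratified front.
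\end{abstract}
\maketitle

\section{Introduction}

The subject of this paper is the formation of singularities in the system
\begin{equation}\label{B}
\left\{
\begin{array}{l}
\p_t\omega+u\cdot\nabla\omega+\mathcal L\omega=\theta_{x_1},\\
u=\nabla^\perp\psi,\quad \Delta\psi=P(\Lambda)\omega,\\
\p_t\theta+u\cdot\nabla\theta=0
\end{array}\right.
\end{equation}
on $\mathbb R^2$, where $\Lambda=(-\Delta)^{1/2}$. We treat two choices of the operators,
\begin{align}
&\mathcal L=\Lambda,&&P(\Lambda)=(\log(I-\Delta))^\gamma,\label{vel}\\
&\mathcal L=\Lambda(\log(2I-\Delta))^{-\gamma},&&P(\Lambda)=I.\label{dis}
\end{align}
The first is the model of Chae and Wu \cite{CW}. The second is the usual Boussinesq system with a logarithmically weakened dissipation.

For the Boussinesq equations with a Laplacian in the velocity equation and no thermal diffusion, global regularity is due to Chae \cite{Ch} and to Hou and Li \cite{HL}. Hmidi, Keraani and Rousset \cite{HKR} lowered the dissipation to the critical operator $\Lambda$, which is the case $\gamma=0$ above. For the critical case with dissipation in both equations see \cite{JMWZ,LWXY}, and for a logarithmically weakened thermal diffusion see \cite{Hm}. Chae and Wu asked by how much the critical case can be exceeded. Theorem 1.1 of \cite{CW} asserts that, for every $\gamma\ge0$ and all data
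\begin{equation}\label{class}
\omega_0\in L^2\cap L^q\cap B^{0,\gamma}_{\infty,1}\quad(q>2),\qquad \theta_0\in L^2\cap B^{0,\gamma}_{\infty,1},
\end{equation}
the system \eqref{B}, \eqref{vel} has a unique global solution with $\omega\in L^2\cap L^q$, $\theta\in L^2\cap L^\infty$ and $\omega,\theta\in L^1_tB^{0,\gamma}_{\infty,1}$. Here $\|f\|_{B^{0,\gamma}_{\infty,1}}=\sum_{j\ge-1}(1+|j|)^\gamma\|\Delta_jf\|_{L^\infty}$.

The singularities known for related equations either occur far from the critical case or use a boundary. The inviscid Boussinesq equations blow up in the presence of a wall \cite{CH}, from data of limited smoothness \cite{EP}, and with a smooth force \cite{AB}. The incompressible porous media equation, whose velocity is a full derivative more singular than the critical one, blows up with a source \cite{CM} and without one \cite{Zh,Dai}. Near the critical case the closest results concern patches on the half-plane. They are due to Kiselev, Ryzhik, Yao and Zlato\v s \cite{KRYZ} for modified SQG equations, and to Miao, Tan, Xue and Xue \cite{MTXX} for logarithmically modified Euler equations.

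We show that a logarithm is enough for blow-up in the whole plane, from continuous data and without a force. By a \emph{H\"older solution} on $[0,T)$ we mean a distributional solution such that, for some $\beta>0$ and locally uniformly in $t<T$, the functions $\omega,\theta$ are bounded in $L^2\cap C^\beta$ and $v=\nabla^\perp\Delta^{-1}\omega$ is bounded in $L^2$. The velocity of such a solution is Lipschitz.

\begin{thm}\label{main}
There is $\gamma_0$ with the following property. Let $\gamma\ge\gamma_0$ and assume \eqref{vel} or \eqref{dis}. Then there are $T<\infty$ and a H\"older solution of \eqref{B} on $[0,T)$, with $\beta=1/60$ and $\theta_0$ compactly supported, such that
\begin{equation}\label{jump}
\theta(s\mathbf a,t)=-\tfrac12\sgn s\qquad\text{for }\ \varepsilon(t)\le|s|\le\tfrac12,
\end{equation}
where $\mathbf a$ is a unit vector and $\varepsilon(t)\to0$ as $t\to T$. In particular $\theta$ loses every modulus of continuity at time $T$, and $\int_0^T\|\nabla u\|_{L^\infty}dt=\infty$. No other H\"older solution has the same initial data.
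\end{thm}

\begin{cor}\label{false}
Theorem 1.1 of \cite{CW} is false for $\gamma\ge\gamma_0$.
\end{cor}

The error in \cite{CW} is in Lemma 4.5 (arXiv numbering). That lemma is used to bound the $B^{0,\gamma}_{\infty,1}$ norm of a transported scalar linearly in $\int\|\nabla u\|_{L^\infty}dt$, and its proof relies on the embedding $B^{0,\gamma}_{\infty,1}\hookrightarrow B^{0,1+\gamma}_{\infty,\infty}$, which does not hold. For $u=(x_1,-x_2)$ the solution $\tanh(e^tx_2)$ has norm of order $t^{1+\gamma}$.

Theorem \ref{main} has two limitations. The data have a power of regularity to spare compared with \eqref{class}, but we do not obtain smooth data. Also $\gamma_0$ is large, and we do not decide what happens for $0<\gamma<\gamma_0$.

The mechanism is as follows. Consider a thin, slightly inclined front with the warm fluid below. A ripple of wavelength $e^{-L}$ grows at a rate $\lambda\sim L^\gamma$. It also feels the shear generated by the front at all larger scales, which has the greater size $S\sim L^{\gamma+1}$. Its suitably normalized height therefore obeys, to leading order, $H_t+SHH_x=\lambda H$. Rarefaction waves of this equation have slope $O(1/L)$ and thin the front at the rate $\lambda$. One wave increases the logarithm of the inverse thickness by a fixed fraction in time $O(L^{1-\gamma})$, and so makes room for a smaller wave. These times are summable.

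We construct the solution backward from the singular time, in the spirit of \cite{Me}. In that direction the stratification is stable, and each wave is an incipient Burgers shock which is stopped by damping. The use of modulated self-similar variables for such shocks comes from \cite{BSV}; see also \cite{OP}, and \cite{BH} for Burgers-type models of vorticity fronts. Blow-up through a cascade of instabilities is the idea of \cite{CM}, and a backward energy estimate with a favorable sign also selects the data in \cite{Zh}. Our version of that estimate is a relative entropy inequality in the sense of \cite{Da}.

Section 2 derives the equation of a sharp front. Section 3 constructs the sequence of waves. Section 4 builds an exact solution around this front and proves the blow-up. Section 5 proves uniqueness and Corollary \ref{false}.

\section{Derivation of the front equation}

This section isolates the part of the velocity that the temperature produces instantaneously, and computes how it moves a sharp front.

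Fix a smooth even function $\chi$, nonincreasing on $[0,\infty)$, equal to $1$ on $[-1,1]$ and to $0$ outside $[-2,2]$. Write $\la s\ra=(1+s^2)^{1/2}$. We use rotated coordinates $z=(x,y)$ in which the upward unit vector is
$$\ee=(e_1,e_2),\qquad e_1=2^{-\gamma},\quad e_2>0.$$
Following \cite{HKR}, put $\mathcal R=\mathcal L^{-1}\p_{x_1}$ and $G=\omega-\mathcal R\theta$. For transported $\theta$, the first two lines of \eqref{B} are equivalent to
\begin{equation}\label{G}
\p_tG+u\cdot\nabla G+\mathcal LG=\nabla\cdot[\mathcal R,u]\theta,\qquad u=K*(\theta\ee)+\nabla^\perp\Delta^{-1}P(\Lambda)G.
\end{equation}
The matrix kernel $K$ has the nonnegative symbol $m(|\xi|)|\xi|^{-3}\xi^\perp\otimes\xi^\perp$, where $m(\rho)$ is $\log^\gamma(1+\rho^2)$ or $\log^\gamma(2+\rho^2)$. Dropping $G$ gives a variant of the fractional Stokes-transport system of \cite{Co}.

We have $K=\nabla^\perp\otimes\nabla^\perp\Gamma$ for a radial function $\Gamma$ with
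$$\p_r\Gamma(r)=\frac1{2\pi}\int_0^\infty m(\rho/r)J_1(\rho)\frac{d\rho}\rho .$$
Set $\mm(r)=\chi(2r)\p_r\Gamma$ and $\nn=-r\p_r\mm$. The function $J_1(\rho)/\rho$ is $O(\la\rho\ra^{-3/2})$ and has integral $1$. Hence, with $L=\log(2/r)\to\infty$ and $c_\gamma=2^\gamma/2\pi$,
\begin{equation}\label{asy}
\mm\sim c_\gamma L^\gamma,\qquad \nn\sim\gamma c_\gamma L^{\gamma-1},\qquad (r\p_r)^j\mm=O(L^{\gamma-j}).
\end{equation}
Let $\nabla\Gamma_0=\mm(|z|)\hat z$, where $\hat z=z/|z|$. Then $K=K_0+K_\infty$, where $K_\infty$ is bounded together with all its derivatives and
\begin{equation}\label{K0}
K_0=\nabla^\perp\otimes\nabla^\perp\Gamma_0=|z|^{-1}\big(\mm\,\hat z\otimes\hat z-\nn\,\hat z^\perp\otimes\hat z^\perp\big).
\end{equation}

In what follows \emph{a prime denotes evaluation at} $x'=x+\xi$, never a derivative. A bar denotes the mean over the interval between $x$ and $x'$. Inside integrals, $\mm$ and $\nn$ are evaluated at $|\xi|$ unless another argument is shown.

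Let $h(x,t)$ be odd in $x$ and let $M(t)$ be a trace-free matrix. Put
$$\theta^h=\tfrac12\sgn(h-y),\quad u^h=K_0*(\theta^h\ee),\quad (U,V)=(u^h+Mz)|_{y=h}.$$

\begin{prop}\label{front}
Let $f=-e_1h_x$ and $\tau=T-t$. The kinematic condition $h_t+Uh_x=V$ is equivalent to $f_\tau-Uf_x=\mathcal F[f]$, where $\mathcal F[f]=e_1(V_x-h_xU_x)$. Moreover
\begin{align}
\mathcal F[f]&=\int\Big\{(-e_2\nn+\mathsf A_1)(f-f')+\mathsf A_2(f-\bar f)+(\mm+\mathsf A_3)(f-\bar f)^2\Big\}\dxi+q_2(f),\label{F}\\
U_x&=\int\Big\{\mathsf A_4(f-f')+(\mm+\mathsf A_5+\mathsf A_6)(f-\bar f)\Big\}\dxi+q_1(f).\label{Ux}
\end{align}
Here $q_j$ is a polynomial of degree at most $j$ with coefficients linear in $M$, and the $\mathsf A_i$ are smooth functions of $(|\xi|,f,\bar f,f')$ supported in $|\xi|\le1$. Together with their derivatives in $\log|\xi|,f,\bar f,f'$, the functions $\mathsf A_3,\mathsf A_6$ are $O(L^\gamma)$ and the others are $O(L^{\gamma-1})$, where $L=\log(2/|\xi|)$. Finally, $\mathsf A_1,\mathsf A_2,\mathsf A_3,\mathsf A_6$ vanish when $f=\bar f=f'=0$.
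\end{prop}

\begin{proof}
The first claim follows by differentiation and oddness. Write $p=h_x$, $q=\bar p$ and $z'=(x',h')$. The curl of $\theta^h\ee$ is the measure $(e_1+e_2p)dx$ on the graph, so $u^h=\nabla^\perp\psi^h$ with
\begin{equation}\label{psi}
\nabla\psi^h(z)=\int\nabla\Gamma_0(z-z')(e_1+e_2p')\,dx'.
\end{equation}
Restrict to $y=h(x)$, remove the interval $|\xi|<\varepsilon$ and differentiate in $x$. The boundary terms contain the factor $2\mm(\varepsilon\la p\ra)=\int_{|\xi|>\varepsilon}\nn(|\xi|\la p\ra)\dxi$. Letting $\varepsilon\to0$, we find that $\frac d{dx}\nabla\psi^h(x,h(x))$ is the integral against $\dxi$ of
\begin{multline*}
\nn(|\xi|\la p\ra)\frac{e_1+e_2p}{\la p\ra}(1,p)\\
+\frac{e_1+e_2p'}{\la q\ra^3}\Big[-\nn(|\xi|\la q\ra)(1+pq)\,(1,q)+\mm(|\xi|\la q\ra)(p-q)\,(-q,1)\Big].
\end{multline*}
For $M=0$, the scalar product of this integral with $(1,p)$ is $V_x-pU_x$, and its second component is $-U_x$. The two terms containing $\nn$ cancel when $p=q=p'$. Taylor's formula gives \eqref{F} and \eqref{Ux}.
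\end{proof}

\section{A cascade of waves on a sharp front}

This section constructs an approximate solution of the front equation which stretches the front at the origin by an arbitrarily large factor within a fixed time.

The parameters are chosen in the following order: a small numerical constant $\eta$; then $\epsilon_0,\epsilon_1,Y,N_1,N,C_1$, all depending on $\eta$ only; then $\gamma$; and finally a large number $L_0$. The letter $c$ denotes numerical constants. The constants $C$ and those in $O(\cdot)$ depend on $\eta$ only, and $C_\gamma$ may also depend on $\gamma$. We write $o(1)$ for quantities that tend to $0$ as $L_0\to\infty$. We write $\epsilon$ for quantities that can be made arbitrarily small by taking first $\gamma$ and then $L_0$ large. All bounds are uniform in the number $n$ of waves.

\subsection{The system of waves}
Let $J=\lceil200/\eta\rceil$, $\delta=1/(4J)$, and
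$$L_k=(1+\eta)^kL_0,\quad b_k=e^{-L_k},\quad \kappa_k=\frac{e_2(\gamma+1)}{L_k},\quad R_k=b_{k-1}^{1+\frac32\delta\eta},\quad \tau_k=\frac{100L_k}{\mm(R_k)}.$$
Put $T=2\tau_1=o(1)$, $R_0=1$, $\tau_0=T$ and $\sigma_k(\tau)=\chi(\tau/\tau_k)$. Note that $\tau_{k+1}\le\epsilon\tau_k$ for $k\ge1$. We assume $|M|\le C_*$, where $C_*$ depends on $\gamma$ and is fixed in Section 4.

Let $f_{-1}(\tau)$ be the spatially constant solution of the front equation with $f_{-1}(0)=0$. For $0\le k\le n$, the $k$th wave is an even function $f_k(x,\tau)$ defined for $\tau\le\min(2\tau_k,T)$. Write
$$f^k=f_{-1}+\dots+f_k,\qquad U^k=U[f^k],\qquad U_k=U^k-U^{k-1}.$$
Let $\Psi(\zeta)$ be the Burgers profile, $\Psi+\Psi^3=\zeta$, and let $\Phi=\Psi_\zeta=(1+3\Psi^2)^{-1}$. The data at $\tau=0$ are
$$f_0=0,\qquad f_k=\alpha_k\kappa_k\Phi(x/b_k),\quad \alpha_k\in[\tfrac13,2]\quad(1\le k\le n).$$

For $k\ge1$ put $a_k=f_k(0,\tau)/\kappa_k$. We call the wave \emph{active} until $a_k$ first equals $\epsilon_0$. While it is active, its width $X_k$ is defined by $\p_x^2f_k(0)=-6f_k(0)/X_k^2$. Afterwards $X_k$ is frozen. Put $X_0=b_0$ and
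\begin{gather*}
s_k=\log(b_k/X_k)-\tfrac94(L_k-L_{k-1}),\qquad \rho_k=(x^2+X_k^2)^{1/2},\\
\tilde\rho_k=\tfrac18(\rho_k^{-2}+R_k^{-2})^{-1/2},\qquad \lambda_k=2e_2\mm(\tilde\rho_k),\qquad S_k=\int_{|\xi|>\rho_k}\mm\dxi .
\end{gather*}
The equations are
\begin{equation}\label{sys}
\p_\tau f_k-U^k\p_xf_k=U_k\p_x\tilde f^{k-1}+\mathcal F_k[f^k]-\mathcal F_k[f^{k-1}]-F_k+\sigma_{k+1}F_{k+1}-(\vartheta_k-1)\lambda_kf_k .
\end{equation}
They differ from the difference of two front equations in four ways.

\begin{enumerate}
\item $\mathcal F_k$ is \eqref{F} with the factor $1-\chi(\xi/b_k^{10})$ inserted in the integral.
\item $\tilde f^{k-1}=\sum_{0\le i<k}\tilde f_i$. Here $\tilde f_i$ is $f_i$ mollified in the variable $\operatorname{arcsinh}(x/X_i)$ at the scale $(b_k/b_i)^{1/8}$, by an even kernel whose moments of orders $1,\dots,J$ vanish.
\item The long-range term $F_k=e_2\int(1-\chi(\xi/R_k))\,\nn f_k'\dxi$ is passed to the next larger wave. Note that $F_0=0$. We set $F_{n+1}=0$.
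\item The last term is a feedback, which will vanish for the right choice of the $\alpha_k$.
\end{enumerate}
In the feedback, $\vartheta_0=1$ and $\vartheta_k=\vartheta(a_k,s_k)$ for $k\ge1$, where $\vartheta$ is a Lipschitz function with values in $[\frac14,4]$ such that
\begin{align*}
&\vartheta=4\ \text{ if } a\ge2,\ \text{ or if } a\ge\tfrac12,\ s\ge1;
&&\vartheta>1\ \text{ only if } a>\tfrac32,\ \text{ or } a>\tfrac14,\ s>0;\\
&\vartheta=\tfrac14\ \text{ if } a=\tfrac13,\ s\le-4;
&&\vartheta<1\ \text{ only if } \tfrac14<a<\tfrac12,\ s<-3.
\end{align*}

The $k$th wave is measured with $\nu=2^{-\gamma}$ and
\begin{gather*}
Z=\rho_k\p_x,\qquad B=(X_k/\rho_k)^\nu\la x/b_k\ra^{-1/2},\qquad w=\la x/b_k\ra^\delta,\\
[f]_j=\sup_x\frac{|Z^jf|}{Bw^j},\qquad \|f\|_j=\max_{i\le j}[f]_i .
\end{gather*}
The Landau-Kolmogorov inequality on intervals of length comparable to $\rho_k/w$ gives
\begin{equation}\label{LK}
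\|f\|_i\le C[f]_0^{1-i/J}([f]_0+[f]_J)^{i/J}.
\end{equation}
Its strain is measured by
$$\Sigma_k=\|\p_xU_k\|_{L^\infty}+L_k^{\gamma+1/2}\|f_k\|_J .$$
In this definition we leave out the contribution of $M$ to $\p_xU_k$, which is at most $C_\gamma|f_k|$.

\begin{prop}\label{waves}
The system \eqref{sys} has a unique solution. It depends continuously on $\alpha=(\alpha_k)$ and, in the weak-$*$ topology, on $M$. It satisfies
\begin{equation}\label{apr}
\|f_k\|_J\le N\kappa_k,\qquad b_k^{1+3\eta}\le X_k\le b_k,\qquad X_k\ge b_k^{1+\delta\eta/10}\ \text{ for }\tau\le2\tau_{k+1},
\end{equation}
and $\|f_0\|_J\le b_0^{\eta/20}$. For $k\ge1$ the following hold.
\begin{enumerate}
\item[(a)] $\|f_k\|_J\le b_k^{20}$ for $\tau\ge\tau_k$, and $\|\p_xU_k\|_{L^\infty}\le C\mm(X_k)$ for all $\tau$.
\item[(b)] Both $\int\Sigma_k\,d\tau$ and $\int\p_xU_k(0,\tau)\,d\tau$ differ from $\frac32(L_k-L_{k-1})$ by at most $\eta^2L_k$.
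\item[(c)] Both $\int_0^{2\tau_{k+1}}\Sigma_k\,d\tau$ and $\int\|(\p_xU_k)_-\|_{L^\infty}d\tau$ are at most $\eta^2L_k$.
\item[(d)] $\vartheta_k-1$ does not change sign. Its integral $I_k$ is positive if $\alpha_k=2$ and negative if $\alpha_k=\frac13$.
\end{enumerate}
\end{prop}

The proof rests on the next lemma, which says that each wave solves a damped Burgers equation up to small errors. The lemma is proved at the end of this section. We drop the index $k$ from $f_k,X_k,\rho_k$ and so on, and write $U=U^k$ and $D=\p_\tau-U\p_x$. Put $\ul=\mm(R_k)$ for $k\ge1$, so that $\ul\le\lambda$, and $\ul=\mm(b_0)$ for $k=0$.

\begin{lemma}\label{local}
Suppose that \eqref{apr} holds for all waves defined at time $\tau$. Then
\begin{gather*}
Df=-\mathcal Af+(Sf-\vartheta\lambda)f+E+\sigma_{k+1}F_{k+1},\\
\mathcal Af=e_2\int\nn\,\big(\chi(\xi/\tilde\rho)-\chi(\xi/b^{10})\big)(f-f')\dxi,
\end{gather*}
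and the following hold.
\begin{enumerate}
\item[(i)] $\|E\|_J\le\epsilon\ul\|f\|_J$ and $\|F_{k+1}\|_J\le b^{\eta/10}$.
\item[(ii)] For $j<J$, $|Z^j(U_x-Sf)|+|Z^jU^{k-1}_x|\le\epsilon\ul w^j$ and $|Z^j\mathcal Af|\le\epsilon\ul Bw^{j+1}\|f\|_J$.
\item[(iii)] Let $j\le J$. If $|Z^jf|/(Bw^j)$ attains at $x$ its maximum over $|x'-x|\le\rho/4$, then $\sgn(Z^jf)Z^j\mathcal Af\ge-\epsilon\ul Bw^j\|f\|_J$ at $x$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Proposition \ref{waves}]
Because of the truncation and the mollification, neither the velocity nor the right side of \eqref{sys} loses derivatives in the weighted $C^J$ spaces. Local existence and uniqueness follow by the usual iteration for transport equations, which contracts in $C^{J-1}$. Since $M$ enters affinely, continuous dependence follows from compactness and uniqueness. It remains to assume \eqref{apr}, improve it, and prove (a)--(d).

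\smallskip\noindent\emph{Step 1: two differential inequalities.} We have $[D,Z]=\mathfrak cZ$ with
$$\mathfrak c=U_x+(X\dot X-xU)/\rho^2.$$
By \eqref{asy}, $|S|\kappa\le C\lambda$, and $\lambda$ varies more slowly than any fixed power of $\rho$. Step 2 will show that $|\dot X/X|\le C\lambda(0)\|f\|_0/\kappa$. Since $U/x$ is the mean of $U_x$ over $[0,x]$, Lemma \ref{local} gives $|Z^i\mathfrak c|\le C\lambda w^i\|f\|_i/\kappa+\epsilon\ul w^i$ for $i<J$. At a point as in (iii), with $j=0$ or $j=J$ respectively, we obtain
\begin{align}
D\frac{|f|}B&\le(Sf-\vartheta\lambda-D\log B)\frac{|f|}B+\mathrm{err},\label{I0}\\
D\frac{|Z^Jf|}{Bw^J}&\le\big(J\mathfrak c+2Sf-\vartheta\lambda-D\log(Bw^J)\big)\frac{|Z^Jf|}{Bw^J}
+\frac{C\lambda}\kappa\sum_{0<i<J}\|f\|_i\|f\|_{J-i}+\mathrm{err},\label{IJ}
\end{align}
where $\mathrm{err}=\epsilon\ul\|f\|_J+\sigma_{k+1}b^{\eta/10}$. A supremum that is not attained is handled with almost maximizing points, since $\mathcal A$ is a bounded operator. In this proof the constants $C$ do not depend on $\epsilon_0,\epsilon_1,Y,N_1,N$.

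For $k=0$ we bound $|\lambda|$ and $|S|\kappa$ by $C\ul$ throughout. The two inequalities show that $\max([f]_0,[f]_J)$ grows at most at the rate $CN\mm(b_0)$, with a source $b_0^{\eta/10}$. Since $\mm(b_0)T\le\epsilon L_0$, the bound for $f_0$ follows. From now on $k\ge1$.

\smallskip\noindent\emph{Step 2: the shape of an active wave.} Let $\zeta=x/X$ and $A=S(0)f(0)$. Note that $B\ge\la\zeta\ra^{-3/5}$ and $\Phi=O(\la\zeta\ra^{-2/3})$. Take $\epsilon_1$ much smaller than $\eta^2\epsilon_0$, and take $Y$ so large that $\Phi\le\frac1{10}\epsilon_1\la\zeta\ra^{-3/5}$ for $|\zeta|\ge Y/2$. Put
$$H=\int_0^xf,\qquad W=\frac1{H^2}\Big(\frac1f-\frac1{f(0)}\Big),\qquad\text{so that}\quad W(0)=\frac3{f(0)^3X^2}.$$
At $\tau=0$ the function $W$ is constant. We propagate $a\le3$ and
\begin{equation}\label{boot}
\Big|\frac W{W(0)}-1\Big|\le\epsilon_1\ \ (|\zeta|\le Y),\qquad |f|\le\epsilon_1\kappa B\ \ (|\zeta|\ge Y),\qquad [f]_J\le N_1\kappa .
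\end{equation}
Integrating $dx/dH=1/f(0)+WH^2$ gives $f=a\kappa\Phi(\zeta)(1+O(\epsilon_1))$ for $|\zeta|\le Y$. Hence $|f|\le\frac12\epsilon_1\kappa B$ for $Y/2\le|\zeta|\le Y$, and on the whole line
\begin{equation}\label{prof}
\|f-a\kappa\Phi\|_0\le C\epsilon_1\kappa,\qquad |Sf-A\Phi|+|U_x-A\Phi|+\Big|\frac Ux-A\frac\Psi\zeta\Big|\le C\epsilon_1\lambda .
\end{equation}

On $|\zeta|\le Y$, Lemma \ref{local} gives
$$Df=(S(0)f-\vartheta\lambda(0))f+E_1,\qquad U_x=S(0)f+E_2,$$
where $E_1/\kappa$ and $E_2$ are even and at most $\epsilon\lambda(0)$ in $C^3_\zeta$. From $\p_xDH=Df-U_xf$ we get
\begin{gather*}
DH=-\vartheta\lambda(0)H+\int_0^x(E_1-fE_2),\\
D\Big(\frac1f-\frac1{f(0)}\Big)=\vartheta\lambda(0)\Big(\frac1f-\frac1{f(0)}\Big)-\Big[\frac{E_1}{f^2}\Big]_0^x .
\end{gather*}
An even $C^3$ function vanishing at the origin is $\zeta^2$ times a Lipschitz function. So $D\log W-3\vartheta\lambda(0)$ is at most $\epsilon\lambda(0)$ in the Lipschitz norm in $\zeta$. At $\zeta=0$ this yields
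\begin{equation}\label{ode}
\frac{\dot a}a=A-\vartheta\lambda(0)+O(\epsilon\lambda(0)),\qquad \dot s=-\frac{\dot X}X=\frac32A+O(\epsilon\lambda(0)).
\end{equation}
By \eqref{asy} and the choice of $\kappa$,
$$\frac A{a\lambda(0)}=\frac{\log(1/X)}{L_k}+o(1)\in[1-\eta,1+4\eta].$$
We also obtain $|D\log(W/W(0))|\le\epsilon\lambda(0)|\zeta|$. By \eqref{prof} and \eqref{ode}, $D\log|\zeta|\ge\epsilon_0\lambda(0)/4$. Integration along characteristics gives $|W/W(0)-1|\le\epsilon$, which improves the first bound in \eqref{boot}.

With $t=\Psi^2$ we have $\frac32(1+t(1+t)^2)\le(1+3t)(t+t^2+\frac32)$. This says that $\frac32\Phi\le(\zeta\Psi+\frac32)/(1+\zeta^2)$. Hence \eqref{prof} and \eqref{ode} give
$$\mathfrak c\le-\tfrac12A\Phi+C\epsilon_1\lambda,\qquad -D\log(Bw^j)\le C\nu\lambda(0)+C\epsilon_1\lambda\le C\epsilon_1\lambda .$$
So the coefficient in \eqref{IJ} is at most $-\lambda/8$, and the same holds in \eqref{I0} for $|\zeta|\ge Y$. Therefore the second bound in \eqref{boot} is never saturated. Applying \eqref{LK} to $f-a\kappa\Phi$ gives $\|f\|_i\le C\kappa(1+\epsilon_1^{1-i/J}N_1^{i/J})$. The sum in \eqref{IJ} is thus at most $C\kappa^2(N_1^{1-1/J}+\epsilon_1N_1)$. For $\epsilon_1$ small and $N_1$ large, the third bound is never saturated either.

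\smallskip\noindent\emph{Step 3: the amplitude and the width.} By \eqref{ode} and the properties of $\vartheta$, the function $s$ increases and:
\begin{itemize}
\item $a\le2$ always, and $a\ge\frac13$ while $s\le-4$;
\item the set $\{a\le\frac12\}$ is invariant, and so is $\{a\ge\frac32\}$ while $s\le0$;
\item $da/ds\le-\frac14$ if $s\ge1$, or if $a\le\frac12$ and $s\ge-3$.
\end{itemize}
So the active phase ends with $-4\le s\le9$. This improves the second bound in \eqref{apr}. Suppose that $\vartheta<1$ at some time. Before that time $a\le\frac32$ and $s<0$. After it, $a\le\frac12$ and $s\le-1$. Hence $\vartheta\le1$ throughout, and (d) follows from the values of $\vartheta$ at $\tau=0$.

We have $\epsilon_0\mm(b)\le\dot s\le C\mm(X)$, and $\mm(b_k^{1+\delta\eta/10})\tau_{k+1}\le\epsilon L_k$. This improves the third bound in \eqref{apr}. It also shows that the active phase ends between the times $2\tau_{k+1}$ and $\tau_k/2$.

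\smallskip\noindent\emph{Step 4: decay.} After the active phase, $\dot X=0$, $\vartheta=1$ and $\sigma_{k+1}=0$. The quantity $\mathcal N=\max([f]_0,\epsilon_0[f]_J/N_1)$ starts below $C\epsilon_0\kappa$. As long as it has this size, $\mathfrak c$, $Sf$ and $D\log(Bw^j)$ are $O(\epsilon_0\lambda)$. By \eqref{LK}, the sum in \eqref{IJ} is then at most $C\epsilon_0\kappa([f]_0+[f]_J)$. For small $\epsilon_0$ we get $\dot{\mathcal N}\le-\frac12\ul\mathcal N$. This proves the first bound in (a). It also improves the first bound in \eqref{apr} if $N$ is a large multiple of $N_1$. The second bound in (a) follows from Lemma \ref{local}(ii).

The decay phase contributes at most $C_\gamma$ to $\int\Sigma_k$, by \eqref{Uk} below. In the active phase, $\Sigma_k$ and $\p_xU_k(0)$ both equal $\frac23\dot s\,(1+O(\epsilon_1/\epsilon_0))$, and $(\p_xU_k)_-\le C\dot s\,\epsilon_1/\epsilon_0$. The total increase of $s$ is $\frac94(L_k-L_{k-1})+O(1)$. This proves (b) and (c).
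\end{proof}

\subsection{The front and its thickness}
From now on
$$f=f_{-1}+\sum_{k=0}^n\sigma_kf_k,\qquad h=-e_1^{-1}\int_0^xf,$$
and $(U,V)$ is the velocity of this front. We replace $f_k$ by $\sigma_kf_k$ in $U_k$ and $\Sigma_k$, which by (a) has no effect on (b) and (c). The thickness $g$ is transported \emph{forward} in time:
$$g_t+(Ug)_x=0,\qquad g|_{t=0}=(x^2+b_0^2)^{3/4}.$$
Let $\Sigma=\sum_k\Sigma_k$, and define $\ell(\tau)$, $r(x,\tau)$ and $\mu(r)$ by
\begin{gather*}
\log\frac1\ell=(1-20\eta)\Big(L_0+\frac23\int_\tau^T\Sigma\Big),\qquad r=\max(|x|,\ell),\\
\mu(r)=c_\gamma\Big((1+5\eta)\log_+\frac1r\Big)^\gamma+C_\gamma,
\end{gather*}
with a large constant $C_\gamma$. We call $\{|x|<\ell\}$ the \emph{core}. Let $k(\tau)$ be the largest $k\le n$ with $\tau\le2\tau_k$. By (b) and (c),
\begin{equation}\label{ell}
b_{k(\tau)}^{1-19\eta}\le\ell(\tau)\le b_{k(\tau)}^{1-23\eta}.
\end{equation}
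Since $(1+5\eta)(1-19\eta)(1+\eta)<1$, the definition of $\tau_k$ gives, for $\ell\le r\le1$ and $r_0\le1$,
\begin{equation}\label{slow}
\tau|r\mu_r|\le\epsilon,\qquad \tau\mu(r)\le\epsilon\log\frac2r,\qquad \int_0^T\mu(\max(\ell,r_0))\,d\tau\le\epsilon\log\frac2{r_0}.
\end{equation}
The third bound follows by summing the second over $k$. We write $\mathsf Q\lesssim r^{a-}$ for $\mathsf Q\le C_\gamma r^{a-c\eta}$, and use $r^{a+}$ in the same way.

\begin{prop}\label{geom}
For $|x|\le8$ we have $|h_x|\le e_1$, $|xf_x|\le1$, and
\begin{gather}
|\p_x^j(h,U,V)|\lesssim r^{1-j-}\quad(j\le3),\label{hUV}\\
|U_x|\le\Sigma+C_\gamma,\qquad\text{and}\qquad |U_x|+|U/x|\le C\mu(r)\ \text{ if }|x|\ge\ell,\label{strain}\\
r^{3/2+}\lesssim g\lesssim r^{3/2-},\qquad |g_x|\lesssim r^{1/2-}.\label{g}
\end{gather}
The constants in the two bounds for $g$ itself do not depend on $C_*$. Moreover, there is $\iota_n>0$ such that, if $\max_k|I_k|\le\iota_n$, then
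\begin{equation}\label{res}
h_t+Uh_x-V=\mathfrak b(t)x+\mathfrak r,\qquad |\mathfrak b|\le1,\quad|\mathfrak r_{xx}|\le1,\quad|\mathfrak r|\le x^2.
\end{equation}
\end{prop}

\begin{proof}
The first two bounds hold because $\sum\kappa_i=o(1)$. By \eqref{Uk} below,
\begin{equation}\label{Ui}
|\p_x^jU_i|\le C_\gamma L_i^{\gamma+1}\rho_i^{1-j}\la x/b_i\ra^{-1/4}\qquad(j\le3).
\end{equation}
The increments of $h$ and $V$ obey the same bound, since $V_x=h_xU_x+\mathcal F/e_1$. In the core we sum over $i\le k(\tau)$ and use \eqref{ell}. Outside the core, the waves with $L_i>(1+\eta)\log(1/r)$ carry a factor $e^{-\eta L_i/8}$. For the other waves we use \eqref{Ui} and (a). This proves \eqref{hUV} and \eqref{strain}.

To estimate $g$ at $(x,\tau)$, follow the characteristic $\dot x=-U$ from $\tau$ to $T$. Then
$$\log\frac1g=-\frac34\log(x(T)^2+b_0^2)+\int_\tau^TU_x .$$
The contributions of $M$ and $f_0$ to the integral are $o(1)$. We may assume $|x|\le1$. Put $\mathsf L=\min(\log\frac1{|x|},L_{k(\tau)})$, which is within $c\eta\mathsf L$ of $\log(1/r)$. Call a wave $i\le k(\tau)$ inner if $L_i\ge(1+10\eta)\mathsf L$, and outer if $L_i\le(1-10\eta)\mathsf L$. By (b), the remaining waves contribute at most $c\eta\mathsf L$.

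While an inner wave is still present, the first bound in (c) and a continuity argument keep the characteristic in $|x|\ge e^{-(1+2\eta)\mathsf L-1}$. There the inner waves contribute $o(1)$, by \eqref{Ui}. The second bound in (c) keeps the characteristic in $|x|\le e^{-(1-2\eta)\mathsf L+1}$ at all times. There \eqref{Ui} lets us replace $\p_xU_i$ by $\p_xU_i(0)$ for the outer waves, with total error $o(1)$.

By (b) and (c), the integral is therefore $\frac32(\mathsf L-L_0)_+$ up to $c(\eta\mathsf L+1)$. The first term is $\frac32\min(\mathsf L,L_0)$ up to the same error; note that there are no outer waves if $\mathsf L<L_0$. This proves the bounds for $g$. Along the characteristic, the derivative of the flow is at most $e^{2\eta\mathsf L+1}$ and $|U_{xx}|\lesssim r^{-1-}$. Differentiating the formula for $\log g$ gives $|g_x|/g\lesssim r^{-1-}$.

Finally, the equations \eqref{sys} add up to the front equation with four errors. The truncation, the mollification and the cutoff $\sigma_k$ each produce an error at most $b_k$ in $C^1$. This follows from \eqref{apr}, from $(b_k/b_{k-1})^{(J-2)/8}\le b_k^{12}$, and from (a). The function $\vartheta_k-1$ has one sign and is Lipschitz in $\tau$, with a constant depending on $n$. So the feedback is as small as we like when the $I_k$ are small. Integration in $x$ gives \eqref{res}.
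\end{proof}

\subsection{Proof of Lemma \ref{local}}
Here again $f=f_k$, and $L=L_k$. Call a function \emph{negligible} if its norm $\|\cdot\|_J$ is $o(L^\gamma)\|f\|_J$. Since $L^\gamma\le C_\gamma\ul$, negligible terms can be put into $E$. We begin with three observations.

First, $Z\int\mathsf G\,dx'=\int(\mathbf Z+\rho_x')\mathsf G\,dx'$ for a function $\mathsf G(x,x')$, where $\mathbf Z=\rho\p_x+\rho'\p_{x'}$. Also
$$\mathbf Z\xi=\xi\,\overline{\rho_x},\qquad \mathbf Z\bar f=\overline{Zf}+\overline{\rho_xf}-\overline{\rho_x}\,\bar f .$$
All $Z^j\rho_x$ are bounded and vary by $O(|\xi|/\rho)$ between $x$ and $x'$. So differentiation preserves the size of our kernels. Moreover, for $j<J$ and $|\xi|\le\rho/2$,
\begin{equation}\label{diff}
|\mathbf Z^j(f-f')|+|\mathbf Z^j(f-\bar f)|\le CBw^j\min(1,w|\xi|/\rho)\|f\|_J .
\end{equation}

Second, for $j\le J$ the weight $Bw^j$ decreases like a power of $\rho$ with local exponent between $\nu$ and $3/5$. So its mean over any interval containing $x$ is at most $CBw^j(x)$, and
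\begin{equation}\label{tail}
\int_{|\xi|>\rho/20}\big((Bw^j)'+\overline{Bw^j}\big)\dxi\le C_\gamma Bw^j .
\end{equation}

Third, let $0\le i<k$. For $1\le j\le J$ and $0\le l\le J$,
\begin{equation}\label{out}
|Z^jf_i|+|Z^j\tilde f_i|\le CN\kappa_i\frac\rho{\rho_i},\qquad \frac\rho{\rho_i}\le\Big(\frac{b_k}{X_i}\Big)^{l\delta}w^l .
\end{equation}
The bound for $Z^{J+1}\tilde f_i$ has the extra factor $(b_i/b_k)^{1/8}$. It follows that $\mathbf Z^j(f_i-f_i')$ and $\mathbf Z^j(f_i-\bar f_i)$ are at most $CN\kappa_i\min(1,|\xi|/X_i)$ for $j\le J$. The only exception is $j=J$, $|\xi|\le\rho/2$. In that case \eqref{out} with $l=J$ gains a power of $b_k$, which makes the truncated integrals below negligible. By \eqref{apr} and the choice of $R_k$,
\begin{equation}\label{sep}
\sum_{i<k}\kappa_i\int|\mm|\min(1,|\xi|/X_i)\dxi\le C\sum_{i<k}\mm(X_i)\le C\Big(\frac{1+\delta\eta/10}{1+3\delta\eta/2}\Big)^\gamma\ul\le\epsilon\ul .
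\end{equation}
Finally, $f^k$, $f^{k-1}$ and their $Z$-derivatives up to order $J$ are $o(1)$.

\smallskip\noindent\emph{The linear term.} The term $-e_2\nn(f-f')$ of $\mathcal F_k$, together with $-F_k$, equals
$$-\mathcal Af-e_2f\int\nn\,(1-\chi(\xi/\tilde\rho))\dxi+e_2\int\nn\,(\chi(\xi/R)-\chi(\xi/\tilde\rho))f'\dxi .$$
The second term is $-\lambda f$ up to a negligible error. The third is negligible by \eqref{tail}, since $|\nn|\le C_\gamma L^{\gamma-1}$ on its support.

The kernel of $\mathcal A$ is nonnegative, apart from a negligible part when $k=0$. If $\mathbf Z+\rho_x'$ is applied to it once or more, the result has total mass at most $C_\gamma L^{\gamma-1}$. Indeed, each term contains $\xi\p_\xi\nn$, the derivative of a cutoff, or a factor $O(|\xi|/\rho)$. Thus
$$|Z^j\mathcal Af-\mathcal AZ^jf|\le C_\gamma L^{\gamma-1}Bw^j\|f\|_J .$$
The bound for $\mathcal A$ in (ii) now follows from \eqref{diff}. Claim (iii) follows because $(Bw^j)'/(Bw^j)=1+O(|\xi|/\rho)$.

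\smallskip\noindent\emph{The nonlinear terms.} Consider $\int\mm(f-\bar f)^2\dxi$ and split it smoothly at $|\xi|\sim\rho$. After differentiation, at least one factor obeys \eqref{diff}. So the short range contributes at most $C_\gamma L^\gamma\kappa\|f\|_JB^2w^j\log(2w)$, which is negligible. In the long range the terms containing $\bar f$ are negligible by \eqref{tail}. What remains is $Sf^2$ up to a negligible error.

The cross term $2\int\mm(f^{k-1}-\bar f^{k-1})(f-\bar f)\dxi$ has norm at most $\epsilon\ul\|f\|_J$, by \eqref{sep}. The terms with $\mathsf A_3$ have the same two forms with an extra factor $o(1)$. The terms with $\mathsf A_1,\mathsf A_2$ are products of one of $f,\bar f,f'$ with a kernel of size $o(L^{\gamma-1})$, integrated over $b^{10}\le|\xi|\le1$. All of these are negligible, and so is the term $q_2$.

\smallskip\noindent\emph{The velocity.} Apply the same estimates to \eqref{Ux}, now with $j<J$ and without truncation. They give $|Z^jU_x^{k-1}|\le\epsilon\ul$ and
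\begin{equation}\label{Uk}
|Z^j(\p_xU_k-Sf)|\le\big(C_\gamma L^\gamma\log(2w)+o(L^{\gamma+1})\big)Bw^j\|f\|_J .
\end{equation}
This proves (ii), because $B\log(2w)\le C$. We also need
\begin{equation}\label{U0}
|U_k|\le C(|S|+C_\gamma)\rho B\|f\|_0 .
\end{equation}
To prove this at $x_0$, split \eqref{psi} at $|x'|=2\rho(x_0)$ and take the increment from $f^{k-1}$ to $f^k$. All slopes are at most $e_1$ in size, so the first part is bounded by $C\int(|\mm|+C_\gamma)(|\bar f|+|f'|)dx'$, which obeys \eqref{U0}. The second part vanishes at $x=0$. For $|x|\le|x_0|$ its derivative is at most $C\int(|\mm|+C_\gamma)(|f|+|\bar f|+|f'|)\dxi$, taken over $\rho(x_0)\le|\xi|\le1$. Integration in $x$ gives \eqref{U0}.

Now consider $U_k\p_x\tilde f^{k-1}=(U_k/\rho)Z\tilde f^{k-1}$. Its norm $\|\cdot\|_0$ is at most $\epsilon\ul\|f\|_0$ by \eqref{U0} and \eqref{sep}, since $(|S|+C_\gamma)\kappa_i\rho/\rho_i\le C\mm(X_i)$. For $1\le j\le J$ we have $|Z^j(U_k/\rho)|\le C_\gamma L^{\gamma+1}Bw^{j-1}\|f\|_J$. So every term in a derivative of the product has a spare factor $w$, and \eqref{out} with $l=1$ gains a power of $b_k$. For the term containing $Z^{J+1}\tilde f_i$ we take $l=J$ and gain $(b_k/X_i)^{1/4}(b_i/b_k)^{1/8}$. All these terms are negligible.

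\smallskip\noindent\emph{The source.} In the norm of the $(k+1)$st wave, $\|F_{k+1}\|_J\le C_\gamma L^\gamma$. For $|x|\ge b_k$, the weights of that wave are at most $Cb_k^{\eta/4}$ times those of the $k$th. For $|x|\le b_k$, we put all derivatives on the kernel and use $|f_{k+1}|\le(b_{k+1}/|x|)^{1/2}$. This gives
$$|Z^jF_{k+1}|\le C_\gamma L^\gamma(b_k/R_{k+1})^{J}(b_{k+1}/R_{k+1})^{1/2}=C_\gamma L^\gamma b_k^{\eta(1/8-3\delta/4)},$$
while $B\ge\frac12b_k^{\delta\eta/10}$ there. This proves (i) and completes the proof. \qed

\section{Finite time blow-up}

This section proves the existence part of Theorem \ref{main}. We solve the temperature equation backward from a thickened front, with the velocity produced by $G$ treated as given. The first four subsections show that the solution stays close to the thickened front. The last one determines $G$, $M$ and $\alpha$ by a fixed point argument and lets $n\to\infty$.

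\subsection{The backward problem}
Let $\Theta$ and $\Pi$ be smooth, odd and nondecreasing, with $\Theta=\frac12$ on $[1,\infty)$, $\Pi(s)=s$ on $[0,2]$ and $\Pi=3$ on $[4,\infty)$. Assume $\max|I_k|\le\iota_n$, and put
$$\varphi^\circ=\chi(|z|/4)\,\Pi\Big(\frac{h-y}g\Big),\qquad\theta^\circ=\Theta(\varphi^\circ).$$
Let $u^G$ be an odd, divergence-free field with $\|u^G\|_{L^\infty_tC^{2-\eta}}\le1$. For a trace-free matrix $M$, let $\mathcal C(M)=\nabla^\perp(\chi(|z|)\psi_M)$, where $\psi_M$ is the quadratic form with $\nabla^\perp\psi_M=Mz$. For a bounded odd function $d$, let
$$\mathcal M[d]=\nabla\big(K_0*(\mathbf 1_{|x|>\ell}\,d\,\ee)\big)(0),\qquad \mathcal K[d]=K_0*(d\,\ee)-\mathcal M[d]z .$$
We solve
\begin{equation}\label{back}
\begin{gathered}
\p_t\varphi+u\cdot\nabla\varphi=0,\qquad\varphi|_{t=T}=\varphi^\circ|_{t=T},\qquad\theta=\Theta(\varphi),\\
u=K*(\theta\ee)+u^G+\mathcal C(M-\widehat M),\\
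\widehat M=\nabla\big(K_\infty*(\theta\ee)+u^G\big)(0)+\mathcal M[\theta-\theta^h]-\begin{pmatrix}0&0\\ \mathfrak b&0\end{pmatrix}.
\end{gathered}
\end{equation}
The last term of $u$ will vanish at the fixed point.

\begin{prop}\label{thick}
The problem \eqref{back} has a unique Lipschitz solution on $[0,T]$, and it is odd. We have $|\widehat M|\le C_*$, $|\varphi-\varphi^\circ|\le\frac12$ and $\|\theta-\theta^\circ\|_{C^{1/50}}\le C_0$, where $C_*$ and $C_0$ depend on $\gamma$ only.
\end{prop}

For fixed $n$ the final datum is Lipschitz. The map $\theta\mapsto u$ is affine and bounded on compactly supported bounded functions, and it takes H\"older functions to Lipschitz fields. So iteration along characteristics gives a unique local solution, which continues as long as $\theta$ is bounded in a H\"older space. Put $d=\theta-\theta^\circ$. We assume
\begin{equation}\label{boot2}
|\varphi-\varphi^\circ|\le\tfrac12,\qquad\|d\|_{C^{1/50}}\le2C_0
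\end{equation}
on an interval ending at $T$, and improve both bounds. The second bound is used only in Subsection \ref{holder}.

Within $|z|\le4$, the first bound confines the supports of $d$ and $\theta-\theta^h$ to $|y-h|\le2g$. By \eqref{g}, $|\mathcal M[\theta-\theta^h]|\lesssim\int_0^1 r^{-1/2-}dr$. This bounds $\widehat M$ by a constant that does not depend on the bound for $M$, and we take this constant as $C_*$. It follows that $\|u\|_{C^{1-\eta/10}}\le C_\gamma$. For $|z|\le1$,
\begin{equation}\label{dec}
u=u^h+Mz+(0,\mathfrak bx)+\mathcal K[\theta^\circ-\theta^h]+\mathcal K[d]+u^{\rm rem},\qquad|u^{\rm rem}|\le C_\gamma|z|^{2-\eta}.
\end{equation}

\subsection{Bound for the residual}
Let $\bn=(-h_x,1)$ and $\Omega=\{|z|\le1,\ |y-h|\le4g\}$. Put
$$Q=h_t-\bn\cdot u-(y-h)U_x,\qquad Q^\circ=Q+\bn\cdot\mathcal K[d].$$
The equation for $g$ gives
\begin{equation}\label{Dphi}
g\,(\p_t+u\cdot\nabla)\frac{h-y}g=Q^\circ-\bn\cdot\mathcal K[d]-\frac{h-y}g(u_1-U)g_x .
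\end{equation}

\begin{lemma}\label{resid}
In $\Omega$ we have $|u_1-U|\lesssim r^{3/2-}$ and $|Q^\circ|\lesssim r^{2-}$.
\end{lemma}

\begin{proof}
We may assume that $r$ is small, so that $|z|\le2r$. Let $\tilde d$ be bounded, odd and supported in $|y-h|\le2g$. The sources with $|x'|\le4r$ contribute $\lesssim r^{3/2-}$ to each of the two terms of $\mathcal K[\tilde d]$. The field of the other sources vanishes at the origin, and its linear part has been subtracted. So it contributes $\lesssim r^2\int_{4r}^2g'\,r'^{-3-}dx'\lesssim r^{3/2-}$. Since $u^h\in C^{1-\eta}$, the first claim follows from \eqref{dec}.

For a field with stream function $\psi$, we have $\bn\cdot\nabla^\perp\psi=\p_x[\psi(x,h+s)]$ at $y=h+s$. In view of \eqref{res} and \eqref{dec}, the second claim therefore follows from
\begin{equation}\label{two}
|\p_x[u_1^h(x,h+s)-u_1^h(x,h)]|\lesssim r^{1/2-},\qquad|\bn\cdot\mathcal K[\theta^\circ-\theta^h]|\lesssim r^{2-}
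\end{equation}
for $|s|\le4g$. Split the sources by a fixed smooth cutoff $\chi_0(x')$, equal to $1$ within distance $r/8$ of the given point and to $0$ beyond distance $r/4$. Let $g_*\lesssim r^{3/2-}$ be ten times the maximum of $g$ on its support. We differentiate the near part at fixed $\xi$ and the far part at fixed $x'$.

For the first bound in \eqref{two} we use \eqref{psi}. In the near part the derivative produces a factor $h_{xx}'$, $(h_x-h_x')/\xi$ or $\p_x\chi_0$, each $\lesssim r^{-1-}$. The difference in $s$ produces the factor $\min(1,g_*/|\xi|)$. In the far part the integrand is $\lesssim g_*|\xi|^{-2-}$. Both integrals are $\lesssim r^{1/2-}$.

For the second bound, write $\theta^\circ-\theta^h=\Xi((y-h)/g)$, where $\Xi$ is odd and supported in $[-1,1]$. The stream function of the near part is
$$\iint(e_2\p_x-e_1\p_y)\Gamma_0(-\xi,\,h-h'+s-\varsigma g')\,\Xi(\varsigma)\,g'\chi_0'\,d\varsigma\,d\xi .$$
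When $\p_x$ falls on the $g'$ inside the kernel, we get $\lesssim g_*^{1-}\sup|g_x|\lesssim r^{2-}$. In the other terms we use $\int\Xi=0$ for $|\xi|\ge g_*$. They are bounded by
$$C\big(g_*\sup|h_{xx}|+\sup|g_x|+g_*/r\big)\int_{|\xi|\le r}\mm\min(1,g_*/|\xi|)\,d\xi\lesssim r^{2-}.$$
In the far part and in $\mathcal M$, the cancellation $\int\Xi=0$ gains a factor $g'/\max(r,r')$ or $g'/r'$ over the first paragraph of this proof. This again gives $r^{2-}$.
\end{proof}

\subsection{The backward energy bound}
Let
$$\mathcal E=\int_{\varphi^\circ}^{\varphi}(\Theta(\varphi)-\Theta(s))\,ds,\qquad \varpi=\chi(2|z|)\,r^{-12/5}e^{-C_1\tau\mu(r)},\qquad\mathcal I=\int\varpi^2g\,\mathcal E\,dz .$$
Then $d^2\le C\mathcal E$, the function $\mathcal E$ vanishes where $d$ does, and
$$(\p_t+u\cdot\nabla)\mathcal E=-d\,(\p_t+u\cdot\nabla)\varphi^\circ .$$

\begin{lemma}\label{energy}
We have $\mathcal I\le1$ and $|\varphi-\varphi^\circ|\le C_\gamma T$. Moreover $|d|\le C_\gamma r^{1/10}$ for $|z|\le1$.
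\end{lemma}

\begin{proof}
Let $D=-(\p_t+u\cdot\nabla)$. By Lemma \ref{resid}, $|D\log g-U_x|\le C_\gamma$ in $\Omega$. In the core $D\log r=\frac23(1-20\eta)\Sigma$, and outside it $|D\log r|\le C\mu$. For large $C_1$, \eqref{slow} and \eqref{strain} give
\begin{equation}\label{Dw}
D\log(\varpi^2g)\le-2\Sigma\,\mathbf 1_{|x|<\ell}-C_1\mu\qquad\text{in }\Omega\cap\{|z|\le\tfrac12\}.
\end{equation}
Put $\mathsf w(x)=\int\varpi|d|\,dy$, so that $\mathsf w^2\le C\int\varpi^2g\,\mathcal E\,dy$. The first and last terms of \eqref{Dphi} contribute to $d\mathcal I/d\tau$ an amount $\lesssim\int r^{-2/5-}\mathsf w\,dx\le C_\gamma\mathcal I^{1/2}$.

It remains to bound $-\int\varpi^2d\,\bn\cdot\mathcal K[d]$ from above. Fix a small $r_\gamma$ depending on $\gamma$ only. The region $|x|\ge r_\gamma$ contributes at most $C_\gamma$ to every integral. The sources there add $\lesssim r^2$ to $\mathcal K[d]$, which is treated like $Q^\circ$. So we may suppose that $d$ is supported in $|x|\le r_\gamma$. Then $\varpi$ depends on $x$ only, $K=K_0$ at all relevant distances, and $|\nabla^jK_0|\le C\mm|z|^{-1-j}$ for $j\le2$.

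Call a pair $(x,x')$ \emph{near} if $|\xi|\le\frac12\min(r,r')$. For the other pairs, $|\xi|\ge\frac13\max(r,r')$. Together with the term $\mathcal M[d]z$, these other pairs give an operator whose kernel is bounded by
\begin{equation}\label{far}
C\mu'\,r/r'^2\quad(r'\le4r),\qquad C\mu'\,r^2/r'^3\quad(r'>4r).
\end{equation}
After multiplication by $\varpi/\varpi'$, this is at most $C(\mu\mu'/rr')^{1/2}\min(r/r',r'/r)^{1/20}$. Schur's test bounds the contribution by $C\int\mu\,\mathsf w^2dx$.

For near pairs we use the sign of $K$. Write $\ee=\mathsf a\,\bn+\mathsf b\,\bn^\perp$. Then $\frac12\le\mathsf a\le1$, $|\mathsf b|\le2e_1$ and $|\mathsf a-\mathsf a'|\le C|f-f'|$. Since the symbol of $K$ is nonnegative,
\begin{equation}\label{pos}
\iint\varpi\varpi'\sqrt{\mathsf a\mathsf a'}\;\bn\cdot K_0(z-z')\bn'\;d(z)\,d(z')\,dz\,dz'\ge0 .
\end{equation}
The pairs that are not near contribute $O(\int\mu\,\mathsf w^2)$ to \eqref{pos}, again by Schur's test. Next,
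$$\bn\cdot(z-z')=(y-h)-(y'-h')+\xi(h_x-\overline{h_x}),$$
and a similar identity holds for $\bn'$. By \eqref{K0}, for near pairs the kernel $\varpi^2\bn\cdot K_0\ee$ differs from the kernel in \eqref{pos} by at most
$$C\varpi\varpi'\frac{\mm(|z-z'|)}{|z-z'|}\Big[\frac{|\xi|}r+|f-\bar f|+|f'-\bar f|+e_1\min\Big(1,\frac{g+g'}{|z-z'|}\Big)\Big].$$

The first term in the bracket contributes $C\int\mu\,\mathsf w^2$. So do the next two when $|x|,|x'|\ge\ell/3$, because $|xf_x|\le1$. Otherwise both points lie in the core. There we use
$$|f_k-\bar f_k|+|f_k'-\bar f_k|\le C\|f_k\|_1\,|\xi|/\max(\rho_k,\rho_k').$$
Schur's test with the function $\rho_k^{-1/2}$ bounds the corresponding operator by $C_\gamma L_k^\gamma\|f_k\|_1=o(\Sigma_k)$.

For the last term, note that $g'$ and $g$ are comparable when $|\xi|\le r^{5/4}$, by \eqref{g}. Schur's test in the variable $z$ bounds this range by $C\int e_1\mm(g)\varpi^2g\,d^2$. Here $e_1\mm(g)\le C\mu$, since $g\ge r^2$ and $e_1=2^{-\gamma}$. The range $|\xi|\ge r^{5/4}$ contributes at most $C\int\mathsf w^2$.

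For large $C_1$, all these errors are absorbed by \eqref{Dw}. Thus $d\mathcal I/d\tau\le C_\gamma(1+\mathcal I^{1/2})$. Since $\mathcal I=0$ at $\tau=0$ and $T=o(1)$, we get $\mathcal I\le1$.

By \eqref{slow} and \eqref{g}, on the part of $\Omega$ where $|x'|\le4r$ we now have $\|d\|_{L^2}\lesssim r^{33/20-}$ and $\|d\|_{L^1}\lesssim r^{29/10-}$. In $\mathcal K[d](z)$ we use $|d|\le1$ for $|z-z'|\le r^3$, the $L^2$ bound for the other near pairs, and the $L^1$ bound with \eqref{far} for the rest. This gives $|\mathcal K[d]|\lesssim r^{33/20-}$ in $\Omega$. By \eqref{Dphi}, $|D\varphi^\circ|\lesssim r^{3/20-}$ in $\Omega$, and $|D\varphi^\circ|\le C_\gamma$ everywhere. Hence $|\varphi-\varphi^\circ|\le C_\gamma T$.

Finally, let $d(z,t)\ne0$ with $|z|\le\frac12$. Then $|\varphi(z,t)|\le\frac32$, so the trajectory through this point stays in $\Omega$. Forward in time, $r$ can increase only outside the core, and at logarithmic rate at most $C\mu$. By \eqref{slow} it stays $\lesssim r(z,t)^{1-}$. Integrating $D\varphi^\circ$ along the trajectory gives the last claim.
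\end{proof}

\subsection{The H\"older bound}\label{holder}
We now improve the second bound in \eqref{boot2}. Constants written $C'$ may depend on $C_0$ and $\gamma$. We take $L_0$ so large that $C'T\le1$.

On $|z|\ge\frac14$ the function $\varphi^\circ$ has Lipschitz constant $C_\gamma$, and $|\nabla u|\le C'$. Particles move by at most $C_\gamma T$. So $d$ has Lipschitz constant $C_\gamma$ on $|z|\ge\frac13$, and we may work in $|z|\le\frac12$.

We claim that, for $|z|\le\frac34$ and $|y-h|\le2g$,
\begin{equation}\label{gradQ}
|\nabla Q|\le C'r^{1/20},\qquad|\nabla u|\le C'r^{-1/40}.
\end{equation}
By \eqref{g}, $|\nabla\theta^\circ|\lesssim r^{-3/2-}$. So the gradient of $K_0*(\theta^\circ\ee)$ is $\lesssim r^{0-}$, and its $C^{1/2}$ seminorm on balls of radius $r^{11/6}$ is $\lesssim r^{-3/4-}$. By \eqref{hUV} and \eqref{res}, $\nabla Q^\circ$ obeys the same seminorm bound. Interpolation with Lemma \ref{resid} on such a ball gives $|\nabla Q^\circ|\lesssim r^{1/6-}$. In $\nabla\mathcal K[d]$, near sources are estimated with
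$$|d(z)-d(z')|\le C'\min(r^{1/10},|z-z'|^{1/50}),$$
and the others as in Lemma \ref{resid}. This gives $|\nabla\mathcal K[d]|\le C'r^{1/20}$, and \eqref{gradQ} follows.

In the coordinates $(x,s)=(x,y-h)$ the flow is $\dot x=u_1$, $\dot s=-sU_x-Q$, and it preserves area. By \eqref{gradQ}, the diagonal entries of its Jacobian matrix are $U_x$ and $-U_x$ up to $C'r^{1/20}$. Also $|\p_x\dot s|\le C'r^{1/20}$ and $|\p_s\dot x|\le C'r^{-1/40}$. For a tangent vector $(\mathsf x,\mathsf s)$, the quantity $r^{1/40}|\mathsf x|+|\mathsf s|$ therefore grows forward in time at logarithmic rate at most $\Sigma\,\mathbf 1_{|x|<\ell}+C\mu+C'$.

Suppose that $r\ge r_0$ along the trajectory. By the definition of $\ell$, the first term has time integral at most $\frac32(1-20\eta)^{-1}\log(1/r_0)$. The second is controlled by \eqref{slow}. So lengths grow by a factor at most $Cr_0^{-2}$.

Take a segment of small length $\varepsilon$ at time $t$, and let $r_0=\varepsilon^{1/5}$. If the segment meets $\{r\le r_0\}$, then $|d|\le C_\gamma\varepsilon^{1/50}$ on it by Lemma \ref{energy}. If not, $\theta^\circ$ varies on it by at most $C_\gamma\varepsilon r_0^{-2}$, and it remains to bound the oscillation of $\theta$. After shortening the segment we may assume $|\varphi|\le1$ on it. Its images under the flow then lie in $|y-h|\le2g$.

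Move the segment forward until it meets $\{r\le r_0\}$, or until time $T$. At that moment its length is at most $Cr_0^3$, so $\theta^\circ$ varies on it by at most $C_\gamma r_0$. Also $|d|\le C_\gamma r_0^{1/10}$ on it, by Lemma \ref{energy} or because $d=0$ at time $T$. Since $\theta$ is transported, its oscillation is at most $C_\gamma\varepsilon^{1/50}$. This constant does not depend on $C_0$, so we may choose $C_0$ larger than it. This completes the proof of Proposition \ref{thick}.

\subsection{Bound for $G$ and the fixed point}
With $u$ and $\theta$ from Proposition \ref{thick}, solve the linear equation for $G$ in \eqref{G} forward in time, with $G|_{t=0}=0$. The solution is even. Put $\widehat u^G=\nabla^\perp\Delta^{-1}P(\Lambda)G$.

\begin{lemma}\label{inertia}
The norms $\|\Lambda^{-1}G\|_{L^2}$, $\|G\|_{L^2\cap C^{1-\eta/2}}$ and $\|\widehat u^G\|_{C^{2-\eta}}$ are at most $1$ on $[0,T]$.
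\end{lemma}

\begin{proof}
Let $\eta_1=\eta/10$. We use only that $\|u\|_{C^{1-\eta_1}}\le C_\gamma$, $|\theta|\le\frac12$, and that $\theta$ is supported in $|z|\le9$. As in \cite{HKR,CW}, Bony's decomposition gives
\begin{equation}\label{comm}
\|\Delta_j[\mathcal R,u]\theta\|_{L^2\cap L^\infty}\le C_\gamma2^{-j(1-2\eta_1)} .
\end{equation}
Indeed, in $[\mathcal R,S_{k-1}u]\Delta_k\theta$ the operator $\mathcal R$ acts through a kernel whose first moment is at most $C_\gamma k^\gamma2^{-k}$. Every other term contains a factor $\Delta_ku$ with $k\ge j-4$.

By \eqref{comm}, $[\mathcal R,u]\theta$ is bounded in $H^{3/4}$. The energy inequality gives $\|G\|_{L^2}^2\le C_\gamma T$. Duhamel's formula, with the equation in divergence form, then gives $\|\Lambda^{-1}G\|_{L^2}\le C_\gamma T$.

For $j\ge0$, the kernel $\mathsf k_j(s,\cdot)$ of $\Delta_je^{-s\mathcal L}$ satisfies
$$\||z|^a\nabla^b\mathsf k_j(s)\|_{L^1}\le C_\gamma2^{j(b-a)}\exp(-s2^{j(1-\eta_1)}/C_\gamma)\qquad(0\le a\le1,\ b=0,1),$$
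by integration by parts on the dyadic annulus. Test the equation at time $s$ against $\mathsf k_j(t-s,z(s)-\cdot)$, where $z(s)$ is a particle trajectory. The drift then appears only through $u-u(z(s))$, and we obtain
$$\|\Delta_jG(t)\|_{L^\infty}\le C_\gamma2^{2j\eta_1}\min(T,2^{-j(1-\eta_1)})\Big(1+\sup_{s\le t}\|G(s)\|_{L^\infty}\Big).$$
Hence $\|G\|_{C^{1-4\eta_1}}\le C_\gamma T^{\eta_1}$, and the lemma follows because $T=o(1)$.
\end{proof}

\begin{proof}[Proof of the existence part of Theorem \ref{main}]
Fix $n$. Let $\mathcal X$ be the set of triples $(\alpha,M,u^G)$ considered above, with $\alpha\in[\frac13,2]^n$, $|M|\le C_*$ and $\|u^G\|_{L^\infty_tC^{2-\eta}}\le1$. It is convex, and it is compact and metrizable in the weak-$*$ topology. Define a map on $\mathcal X$ by sending $\alpha_k$ to the point of $[\frac13,2]$ nearest to $\alpha_k-I_k$, and
$$(M,u^G)\mapsto\chi\big(2\max_k|I_k|/\iota_n\big)\,(\widehat M,\widehat u^G).$$
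The right side is understood as zero when $\max|I_k|\ge\iota_n$.

By Proposition \ref{thick} and Lemma \ref{inertia}, this map takes $\mathcal X$ into itself. It is continuous. Indeed, along a convergent sequence the functions $f_k,g,\ell,\varphi,G$ converge locally uniformly, by the bounds above and uniqueness, because $M$ and $u^G$ enter all the equations affinely. They also enter $\widehat M$ affinely.

The Schauder-Tychonoff theorem gives a fixed point. By Proposition \ref{waves}(d), all $I_k$ vanish there, and so $\vartheta_k\equiv1$. Hence $M=\widehat M$ and $u^G=\widehat u^G$. Thus \eqref{G} holds, and $\theta$ and $\omega=G+\mathcal R\theta$ solve \eqref{B} on $[0,T]$.

The time $T$ does not depend on $n$. For $T-t>2\tau_{k+1}$ we have $\ell\ge b_k$, so $\theta^\circ$ is Lipschitz uniformly in $n$. Therefore $\theta$ is bounded in $C^{1/50}$ and $\omega$ in $L^2\cap C^{1/60}$, uniformly in $n$ and locally uniformly in $t<T$. Since $\theta$ is odd and compactly supported, $v$ is bounded in $L^2$. By the Arzel\`a-Ascoli theorem, a subsequence converges as $n\to\infty$ to a H\"older solution on $[0,T)$.

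If $T-t\le2\tau_k$ and $n\ge k$, then $2g(0,t)\le b_k$ by \eqref{ell} and \eqref{g}. Since $|\varphi-\varphi^\circ|\le\frac12$, we have $\theta(0,y,t)=-\frac12\sgn y$ for $b_k\le|y|\le\frac12$. This passes to the limit and proves \eqref{jump}. If $\|\nabla u\|_{L^\infty}$ were integrable on $[0,T)$, then $\theta$ would stay bounded in $C^{1/50}$, contrary to \eqref{jump}.
\end{proof}

\section{Uniqueness}

This section proves the last assertion of Theorem \ref{main} and deduces Corollary \ref{false}.

\begin{thm}\label{uniq}
Let $\gamma\ge0$ and assume \eqref{vel} or \eqref{dis}. Two H\"older solutions of \eqref{B} with the same initial data coincide.
\end{thm}

\begin{proof}
We use the velocity formulation of \cite{CW},
$$\p_tv+u^\perp\omega+\mathcal Lv=-\nabla p+\theta\ee,$$
whose curl is the vorticity equation. Let $u,v,\theta$ now denote the differences of the two solutions. After a change of the pressure,
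\begin{gather*}
\p_tv+u^{(2)}\cdot\nabla v+\mathcal Lv+\nabla p=-\sum_jv_j\nabla u^{(2)}_j-u^\perp\omega^{(1)}+\theta\ee,\\
\p_t\theta+u^{(2)}\cdot\nabla\theta=-u\cdot\nabla\theta^{(1)} .
\end{gather*}
Let $0<3s<\min(\beta,1)$, and let $\mathcal Y(t)$ be the supremum over $[0,t]$ of $\|v\|_{H^s}+\|\theta\|_{H^{3s-1}}$. Constants now depend on the two solutions. Since $\nabla\cdot u=0$, Bony's decomposition gives
$$\|\Delta_j(u\cdot\nabla\theta^{(1)})\|_{L^2}\le C2^{j(1-\beta)}\|u\|_{L^2}\le C2^{j(1-\beta)}\|v\|_{H^s}.$$
Transport by a divergence-free Lipschitz field is bounded on $H^{3s-1}$, so $\|\theta(t)\|_{H^{3s-1}}\le Ct\,\mathcal Y(t)$. Also $\|[\Delta_j,u^{(2)}\cdot\nabla]v\|_{L^2}\le C\|v\|_{L^2}$. The energy estimate for each dyadic block gives
$$2^{js}\|\Delta_jv(t)\|_{L^2}\le C\min(t,2^{-j(1-s)})2^{j(1-2s)}\mathcal Y(t)\le Ct^{s/2}2^{-js/2}\mathcal Y(t).$$
Thus $\mathcal Y(t)\le Ct^{s/2}\mathcal Y(t)$, and $\mathcal Y$ vanishes for small $t$. Iteration completes the proof.
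\end{proof}

\begin{proof}[Proof of Corollary \ref{false}]
Suppose that the assertion of \cite{CW} holds for some $\gamma\ge\gamma_0$, and take the solution of Theorem \ref{main}. At each time $t_1<T$ it satisfies \eqref{class}. It can therefore be continued from $t_1$ to a global solution in the class of \cite{CW}. By the asserted uniqueness, all these global solutions coincide, so they agree with ours on $[0,T)$. Since $\|\nabla u\|_{L^\infty}\le C(\|\omega\|_{L^2}+\|\omega\|_{B^{0,\gamma}_{\infty,1}})$, we get $\int_0^T\|\nabla u\|_{L^\infty}dt<\infty$. This contradicts Theorem \ref{main}.
\end{proof}

\end{document}
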